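\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\V}{\mathrm{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\Si}{\mathfrak{S}}

\title{Integral functor cohomology of number rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
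\sloppy

\begin{abstract}
Let $R$ be the ring of integers of a number field. We determine the extension groups, in the category of all functors on finitely generated projective $R$-modules, between an arbitrary strict polynomial functor and a tensor product of symmetric, exterior and divided powers. They are extension groups over a Schur algebra, with coefficients in an explicit product of de Rham and Koszul complexes. This lifts to number rings, with all the torsion, computations of Franjou, Friedlander, Scorichenko and Suslin over finite fields.
\end{abstract}

\maketitle

\section{Introduction}

This article computes the torsion in functor cohomology over the ring of integers $R$ of a number field. Let $\F_R$ be the category of all functors from finitely generated projective $R$-modules to $R$-modules. For polynomial functors $F$ and $G$, the groups $\Ext^*_{\F_R}(F,G)$ are what one needs to pass from the stable cohomology of $GL_n(R)$ with constant coefficients to its stable cohomology with coefficients in $\Hom_R(F(R^n),G(R^n))$.

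The first example is the inclusion functor $I$. Its self-extensions are dual to topological Hochschild homology \cite{PW}. By the theorems of B\"okstedt \cite{Bok} and of Lindenstrauss and Madsen \cite{LM}, if $\dd$ is the different of $R$ then
\begin{equation}\label{eq-THH}
\Ext^0_{\F_R}(I,I)=R,\quad \Ext^{2i-1}_{\F_R}(I,I)=0,\quad \Ext^{2i}_{\F_R}(I,I)\simeq R/i\dd\quad(i\ge1).
\end{equation}
Franjou and Pirashvili \cite{FP} treated the case where $R=\Z$, $F=I$ and $G$ is a symmetric or exterior power. Touz\'e \cite[Section 4.4]{Tou} bounded the torsion of $\Ext^*_{\F_R}(F,G)$ when the degree of $F$ is less than the weight of $G$. When neither functor is additive, the only computations in all degrees that we know of reduce to the additive case, by the K\"unneth formula or by inverting small primes.

Much more is known in prime characteristic. Over a finite field, Franjou, Friedlander, Scorichenko and Suslin \cite{FFSS} compared functor cohomology with the cohomology of strict polynomial functors, and computed it for six of the nine pairs formed from the functors $\Gamma^*$, $\Lambda^*$, $S^*$. Touz\'e \cite{Troesch} and Cha\l upnik \cite{Cha} removed the Frobenius twists which occur in the comparison. Djament and Touz\'e \cite{DT1,DT2} extended the comparison to $\mathbb{F}_p$-linear source categories. These results do not apply to $\Z$, and they cannot see elements of order $p^2$.

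We prove a comparison theorem over $R$ itself. It involves two families of complexes of strict polynomial functors, graded cohomologically.
\begin{itemize}
\item For a nonzero ideal $\mathfrak a$ of $R$, let $\Omega^d(\mathfrak a)$ be the following subcomplex of the de Rham complex, starting in degree zero:
$$\mathfrak a^dS^d\to \mathfrak a^{d-1}S^{d-1}\otimes\Lambda^1\to\dots\to \mathfrak aS^1\otimes\Lambda^{d-1}\to\Lambda^d\;.$$
\item Let $\p$ be a maximal ideal, $q=|R/\p|$ and $s\ge0$. Let $I^{(s)}_\p$ be the twist of $V\mapsto V/\p V$ by the $q^s$-th power Frobenius. It is a quotient of $\Gamma^{q^s}$, with kernel $N$ say. Let $L^d_{\p,s}$ be the following Koszul complex, ending in degree zero:
$$\Lambda^d(N)\to\Lambda^{d-1}(N)\otimes\Gamma^{q^s}\to\dots\to S^d(\Gamma^{q^s})\;.$$
It is the derived $d$-th symmetric power of $I^{(s)}_\p$.
\end{itemize}
Let $\M=\bigoplus\M^{a,b}$ be the tensor product of all the factors in the table below. Each factor is a direct sum over $d\ge0$. In a biweight $(a,b)$, the integer $a$ is the weight as a strict polynomial functor and $b$ is a label.
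$$\begin{array}{l|l|l}
\text{one factor for each}&d\text{-th summand}&\text{biweight}\\\hline
\text{(a single factor)}&\Lambda^d[d]&(d,d)\\
i\ge1&\Omega^d(i\dd)[-(2i-2)d]&(d,d)\\
\p,\ s\ge1,\ m\ge0&L^d_{\p,0}[-2q^smd]&(d,q^sd)\\
\p,\ s\ge1,\ m\ge0&L^d_{\p,s}[-2q^smd]&(q^sd,d)
\end{array}$$
Each $\M^{a,b}$ is a finite sum in each cohomological degree. Let $\Sigma^{\pm1}$ be the Dold--Puppe operations $X(V)\mapsto X(V[\pm1])$, see section \ref{sec-2}. We put
$$\M^a(S^b)=\Sigma^{-1}\M^{a,b},\quad \M^a(\Lambda^b)=\M^{a,b}[-b],\quad \M^a(\Gamma^b)=\Sigma\M^{a,b}[-2b],$$
and $\M^a(G\otimes G')=\bigoplus_{a'+a''=a}\M^{a'}(G)\otimes\M^{a''}(G')$. Finally, $\PP_{a,R}$ denotes the category of homogeneous strict polynomial functors of weight $a$. It is the category of modules over a Schur algebra.

\begin{theorem}\label{thm-main}
Let $G$ be a tensor product of symmetric, exterior and divided powers. For all $F\in\PP_{a,R}$ there is an isomorphism, natural in $F$:
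$$\Ext^*_{\F_R}(F,G)\simeq\Ext^*_{\PP_{a,R}}(F,\M^a(G))\;.$$
If $G$ has weight $a$, the forgetful map $\Ext^*_{\PP_{a,R}}(F,G)\to\Ext^*_{\F_R}(F,G)$ is split injective.
\end{theorem}

By duality the roles of $F$ and $G$ may be exchanged. The theorem covers all nine pairs of classical functors. Here is one of them in closed form. We write $M\langle a,b;n\rangle$ for a module $M$ placed in biweight $(a,b)$ and cohomological degree $n$.

\begin{theorem}\label{thm-explicit}
The module $\bigoplus_{a,b}\Ext^*_{\F_R}(\Gamma^a,\Lambda^b)$ is the cohomology of the derived tensor product of $R\oplus R\langle1,1;0\rangle$ and of the complexes
\begin{align*}
&R\oplus\textstyle\bigoplus_{d\ge1}(R/di\dd)\,\langle d,d;\,(2i-1)d+1\rangle &&(i\ge1),\\
&R\oplus\textstyle\bigoplus_{d\ge1}(R/\p)\,\langle d,q^sd;\,(2m+1)q^sd\rangle &&(\p,\ s\ge1,\ m\ge0),\\
&R\oplus\textstyle\bigoplus_{d\ge1}(R/\p)\,\langle q^sd,d;\,(2mq^s+1)d\rangle &&(\p,\ s\ge1,\ m\ge0).
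\end{align*}
\end{theorem}

As in \cite{Tou}, we introduce a parameter $V$, so that the groups to be computed become values of strict polynomial functors. As in \cite{Troesch,Cha}, the comparison then amounts to identifying one complex of such functors, here $K(V)=\RHom_{\F_R}(\Gamma^*(\Hom(V,-)),\Lambda^*)$. We do this in section \ref{sec-3}, one prime at a time, in three steps.
\begin{enumerate}
\item The reduction of $K$ modulo $\p$ has a filtration whose graded object is computed by \cite{FFSS}.
\item The coproduct of $K$ separates the products of different factors. What remains is rigid: a vanishing lemma forces it to be a sum of de Rham and Koszul complexes over $R_\p$, whose differentials are dictated by the case $F=I$. This is the step which recovers the higher torsion.
\item The factors which involve Frobenius twists are obtained by composing with classes constructed in the second step.
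\end{enumerate}
In section \ref{sec-4} we apply the result to the classical functors, to Mac Lane cohomology, and to general linear groups.

\section{Background}\label{sec-2}

\subsection{Functor categories}
We refer to \cite{FS} and \cite[Section 2]{Tou} for polynomial and strict polynomial functors. Let $\V_R$ be the category of finitely generated projective $R$-modules. The functors $\Gamma^{a,V}=\Gamma^a(\Hom_R(V,-))$ are projective generators of $\PP_{a,R}$, and $\Hom(\Gamma^{a,V},F)=F(V)$. For $W\in\V_R$ we put $F_W=F(W\otimes-)$. Tensor products of complexes are derived, and $X[1]^n=X^{n+1}$. We regard derived categories as stable $\infty$-categories \cite{Lur}, so that cones and filtered objects are functorial.

Let $X$ be a complex of polynomial functors of bounded degree. Taking for $W$ the simplicial module $K(R,1)$, we let $\Sigma X$ be the total normalized complex of $X_W$. The dual cosimplicial module defines $\Sigma^{-1}X$. In both cases the normalized complex is bounded in the direction of $W$. On strict polynomial functors, $\Sigma$ and $\Sigma^{-1}$ are inverse equivalences which commute with tensor products \cite{Ringel}. The d\'ecalage isomorphisms \cite[I.4.3.2]{Ill}
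\begin{equation}\label{eq-dec}
\Sigma S^b\simeq\Lambda^b[b]\;,\qquad\Sigma\Lambda^b\simeq\Gamma^b[b]
\end{equation}
are compatible with products and coproducts. They imply
\begin{equation}\label{eq-yoneda}
\RHom_{\PP}(\Lambda^a,X)\simeq(\Sigma X)(R)[-a],\qquad \RHom_{\PP}(S^a,X)\simeq(\Sigma^2X)(R)[-2a].
\end{equation}

The forgetful functor $\PP_{a,R}\to\F_R$ is exact. Its derived right adjoint $\rho^a$ is given by
$$\rho^a(G)(V)=\RHom_{\F_R}(\Gamma^{a,V},G)\;.$$
Thus $\Ext^*_{\F_R}(F,G)\simeq\Ext^*_{\PP_{a,R}}(F,\rho^aG)$, naturally in $F$. The family $\rho=(\rho^a)_a$ is right adjoint to a symmetric monoidal functor, so it is lax symmetric monoidal.

\begin{lemma}\label{lm-rho}
Let $G$, $G'$ be polynomial functors with values in $\V_R$.
\begin{enumerate}
\item The cohomology functors of $\rho^aG$ have finitely generated values, and $\rho^a$ commutes with localization of the values.
\item The product $\rho(G)\otimes\rho(G')\to\rho(G\otimes G')$ is an isomorphism.
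\item We have $\rho^a(\Sigma^{\pm1}G)\simeq\Sigma^{\pm1}\rho^a(G)$.
\item If $G\in\PP_{b,R}$ and $\lambda\in R$, then $\lambda^a-\lambda^b$ kills $H^*(\rho^aG)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By lemma \ref{lm-fp}, $\Gamma^{a,V}$ has a resolution by finitely generated projectives of $\F_R$. This gives (1). It also gives (2), by the adjunction between sum and diagonal, the formula $\Gamma^{*,V}(U\oplus U')=\Gamma^{*,V}(U)\otimes\Gamma^{*,V}(U')$ and the K\"unneth formula. If $J$ is an injective resolution of $G$, then $J_W$ is one of $G_W$, and $\Hom(\Gamma^{a,V},J_W)=\Hom(\Gamma^{a,V\otimes W},J)$ naturally in $W$. This gives (3). Finally, the maps $F(\lambda)$ form an endomorphism of the identity functor of $\F_R$. It acts by $\lambda^a$ on $\Gamma^{a,V}$ and by $\lambda^b$ on $G$, whence (4).
\end{proof}

Statement (2) also holds over a finite field, with the same proof.

\subsection{Computations over a finite field}
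Let $k=\mathbb{F}_q$. Besides \eqref{eq-THH}, we use the following two results.

\begin{theorem}[\cite{FLS}]\label{thm-FLS}
Let $s\ge0$. The spaces $\Ext^n_{\F_k}(I,S^{q^s})$ and $\Ext^n_{\F_k}(\Gamma^{q^s},I)$ have dimension one if $2q^s$ divides $n$, and vanish otherwise. The space $\Ext^n_{\F_k}(I,\Lambda^{q^s})$ has dimension one if $n\equiv q^s-1\bmod 2q^s$, and vanishes otherwise. The Verschiebung $\Gamma^{q^s}\to I$ induces a surjection $\Ext^*_{\F_k}(I,I)\to\Ext^*_{\F_k}(\Gamma^{q^s},I)$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 6.3]{FFSS}}]\label{thm-FFSS}
The algebra $\bigoplus_{a,b}\Ext^*_{\F_k}(\Gamma^a,S^b)$ is the polynomial algebra on its components of biweights $(1,q^s)$, $s\ge0$, and $(q^s,1)$, $s\ge1$. The algebra $\bigoplus_{a,b}\Ext^*_{\F_k}(\Gamma^a,\Lambda^b)$ is the exterior algebra on its components of the same biweights.
\end{theorem}

The next lemma is the source of the rigidity.

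\begin{lemma}\label{lm-vanish}
Let $0\le u,v\le d$. The functor $S^{d-v}\otimes\Lambda^v$ has finite injective dimension in $\PP_{d,k}$, and
$$\Ext^r_{\PP_{d,k}}(S^{d-u}\otimes\Lambda^u,S^{d-v}\otimes\Lambda^v)=0\quad\text{for }r>|u-v|\;.$$
\end{lemma}
\begin{proof}
Tensor products of symmetric powers are injective. For $c\ge1$, the bar complex of $S^*$ gives an injective resolution $\Lambda^c\to\otimes^c\to\dots\to S^c$ of length $c-1$. This proves the first claim. By the exponential property \cite[Section 1]{FFSS}, the graded space to be computed is a sum of terms
$$\Ext^*(S^{c_1},S^{c_1})\otimes\Ext^*(S^{c_2},\Lambda^{c_2})\otimes\Ext^*(\Lambda^{c_3},S^{c_3})\otimes\Ext^*(\Lambda^{c_4},\Lambda^{c_4})$$
with $c_3+c_4=u$ and $c_2+c_4=v$. The first and last factors lie in degree zero, the latter by \eqref{eq-dec}. The third is dual to $\Lambda^{c_3}(k)$ and lies in degree zero. So a nonzero term has $c_3\le1$, hence $c_2\le v-u+1$, and it lies in degrees at most $\max(0,c_2-1)\le|u-v|$.
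\end{proof}

\section{The comparison theorem}\label{sec-3}

We put $K^{a,b}=\rho^a(\Lambda^b[b])$. Since $\bigoplus_b\Lambda^b[b]$ is a commutative differential graded algebra, $K=\bigoplus K^{a,b}$ is a commutative algebra. Let $\eta:\Lambda^d[d]\to K^{d,d}$ be the unit of the adjunction. By \eqref{eq-dec} and lemma \ref{lm-rho}(2,3), theorem \ref{thm-main} follows from the next statement.

\begin{theorem}\label{thm-K}
There are isomorphisms $\M^{a,b}\simeq K^{a,b}$ in the derived category of $\PP_{a,R}$. For $a=b$, the restriction to the summand $\Lambda^a[a]$ is $\eta$.
\end{theorem}

Until section \ref{subsec-end} we fix a maximal ideal $\p$. We put $A=R_\p$ and $k=R/\p=\mathbb{F}_q$, and we choose $t\in R$ generating $\p A$. We localize the values of all functors at $\p$ without changing notation, and we write $\overline X=X\otimes_Ak$.

\subsection{Reduction modulo a prime}

\begin{definition}
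An object of $\C_a$ is a complex $X$ in $\PP_{a,A}$, together with a finite filtration $0=F_{-1}\overline X\to F_0\overline X\to\dots\to\overline X$ in the derived category of $\PP_{a,k}$. We require the complexes to be bounded below, with finitely generated cohomology in each degree. A morphism is a morphism of complexes together with a filtered lift of its reduction. Thus $\C_a$ is a fibre product of stable $\infty$-categories. We put
$$E(X)=\textstyle\bigoplus_jH^*(\gr_j\overline X)\;.$$
\end{definition}

We omit the index $a$ when convenient. Tensor products and parameterization are defined on $\C$. The functor $E$ commutes with both, and turns triangles into long exact sequences. By Nakayama's lemma it detects isomorphisms. Also, if $E(X)$ lies in degrees $\ge n$, then so does $H^*(X)$.

If $T\in\PP_{a,A}$ has free values, $T\{j\}$ denotes $T$ with $\overline T$ placed in filtration $j$. The definition gives the following descriptions.
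\begin{enumerate}
\item[(a)] A morphism $Y\to T\{j\}[-n]$ is a morphism $Y\to T[-n]$, together with a factorization of its reduction through $\overline Y/F_{j-1}\overline Y$.
\item[(b)] The complex $\RHom_\C(T\{j\},Y)$ is the fibre of the map $\RHom(T,Y)\to\RHom(\overline T,\overline Y/F_j\overline Y)$.
\end{enumerate}

For $s\ge0$ we put $w_s=(1,q^s)$ and $V_s=V$. For $s<0$ we put $w_s=(q^{|s|},1)$, and $V_s$ is the $q^{|s|}$-th power Frobenius twist of the $k$-vector space $V$.

\begin{proposition}\label{prop-E}
The complexes $K^{a,b}$, their products and the maps $\eta$ lift to $\C$, the source of $\eta$ being in filtration zero. As an algebra in strict polynomial functors,
$$E(K)(V)\simeq\bigotimes_{s\in\Z,\ m\ge0}\Lambda^*(V_s\,x_{s,m})\otimes S^*(V_s\,y_{s,m})\;.$$
The symbols $x_{s,m}$ and $y_{s,m}$ have biweight $w_s$, and cohomological degrees $2q^{|s|}m-1$ and $2q^{|s|}m$ respectively. The first has filtration $0$. The filtration of the second is the second coordinate of $w_s$.
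\end{proposition}
\begin{proof}
Let $\pi:\V_R\to\V_k$ be the reduction. Precomposition $\pi^*$ goes from $\F_k$ to the functors from $\V_R$ to $k$-vector spaces. Let $\pi_*$ be its derived right adjoint, and let $\rho_k$ be the analogue of $\rho$ over $k$. The functors $\Gamma^{a,V}$ and $\Lambda^b$ have projective values, and their reductions are $\pi^*\Gamma^{a,\overline V}$ and $\pi^*\Lambda^b$. Hence
$$\overline K^{a,b}\simeq\rho^a_k(\pi_*\pi^*\Lambda^b)[b]\;.$$
We filter it by the truncations $\tau^{\le j}\pi_*\pi^*\Lambda^b$. The right adjoints and the truncation filtration are lax monoidal, so the products are filtered. The reduction of $\eta$ factors through $F_0$ by the unit $\Lambda^b\to\pi_*\pi^*\Lambda^b$.

Let $W\in\V_k$, and let $P_\bullet$ be a simplicial resolution of the dual $W^\vee$ by objects of $\V_R$. Then $U\mapsto k[P_\bullet\otimes_RU]$ is a projective resolution of $U\mapsto k[\Hom_k(W,U/\p U)]$. Therefore $(\pi_*\pi^*\Lambda^b)(W)$ is computed by $\Lambda^b(Q^\bullet)$, with $Q^\bullet=\Hom_R(P_\bullet,k)$. The cohomology of $Q^\bullet$ is $W$ in degree $0$ and $\Ext^1_R(W^\vee,k)\simeq W$ in degree $1$. A cosimplicial vector space is homotopy equivalent to the sum of its shifted cohomology groups, uniquely up to homotopy. So \eqref{eq-dec} gives isomorphisms
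$$H^j(\pi_*\pi^*\Lambda^b)\simeq\Lambda^{b-j}\otimes S^j\;,$$
natural in $W$ and compatible with products. In particular the filtration is finite. By lemma \ref{lm-rho}(2) over $k$,
$$E(K)(V)\simeq\Ext^*_{\F_k}(\Gamma^{*,V},\Lambda^*)\otimes\Ext^*_{\F_k}(\Gamma^{*,V},S^*)\;.$$
A class of $\Ext^n(\Gamma^{a,V},\Lambda^b)$ has degree $n-b$ and filtration $0$. A class of $\Ext^n(\Gamma^{a,V},S^b)$ has degree $n$ and filtration $b$.

Both factors take direct sums in $V$ to tensor products. So theorem \ref{thm-FFSS} holds for all $V$: they are the exterior and the symmetric algebra on their components of biweights $w_s$. These components are additive in $V$, hence sums of copies of $V_s$ by \cite[Section 3.1]{Tou}. Their degrees are given by theorem \ref{thm-FLS}.
\end{proof}

The $r$ inclusions $A\to A^r$ and the product define a morphism $K^{\otimes r}\to K_{A^r}$ in $\C$. It is an isomorphism by proposition \ref{prop-E}. Composing its inverse with the diagonal $K\to K_{A^r}$, we get a coproduct
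$$\Delta_r:K\to K^{\otimes r}\;.$$
On $E(K)$, this is the iterated coproduct for which the generators are primitive.

\subsection{A rigidity lemma}

\begin{lemma}\label{lm-rigid}
Let $Y\in\C_d$. Assume that for each $n$ the functor $E^n(Y)$ is either zero, or isomorphic to $S^{d-u_n}\otimes\Lambda^{u_n}$ and concentrated in one filtration $j_n$. Assume that $|u_n-u_{n'}|\le|n-n'|$ whenever both are defined. Put $T_n=S^{d-u_n}\otimes\Lambda^{u_n}\in\PP_{d,A}$, or $T_n=0$ if $E^n(Y)=0$.
\begin{enumerate}
\item There is a tower $\dots\to Y_{n+1}\to Y_n\to\dots\to Y$ in $\C$ such that $E(Y_n)$ maps isomorphically onto $E^{\ge n}(Y)$, and the cone of $Y_{n+1}\to Y_n$ is $T_n\{j_n\}[-n]$.
\item The connecting maps make $T_\bullet$ a complex with the same cohomology as $Y$. The cone $Y_{[n,n']}$ of $Y_{n'+1}\to Y_n$ has underlying complex $T_n\to\dots\to T_{n'}$.
\item If the differential $T_{n'}\to T_{n'+1}$ is zero, then $Y_n\to Y_{[n,n']}$ has a section in $\C$.
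\end{enumerate}
\end{lemma}
\begin{proof}
(1) We take $Y_n=Y$ for $n\ll0$. Suppose that $Y_n$ is constructed. If $T_n=0$ we put $Y_{n+1}=Y_n$. Otherwise put $T=T_n$ and $j=j_n$. Lemma \ref{lm-vanish} gives $\Ext^{n'-n+1}(\overline T_{n'},\overline T)=0$ for all $n'\ge n$. As $\overline T$ has finite injective dimension, it follows that
\begin{equation}\label{eq-obs}
H^1\RHom(Z,\overline T[-n])=0
\end{equation}
whenever $Z$ is a truncation of some $\gr_{j'}\overline Y_n$, or a finite extension of such complexes.

We use \eqref{eq-obs} three times. For $Z=\tau^{>n}\gr_j\overline Y_n$, it shows that the isomorphism $H^n(\gr_j\overline Y_n)\simeq\overline T$ comes from a morphism $\gr_j\overline Y_n\to\overline T[-n]$. For $Z=\overline Y_n/F_j\overline Y_n$, it shows that this morphism extends to $\overline Y_n/F_{j-1}\overline Y_n$. Now let $C=\RHom(Y_n,T[-n])$. Its cohomology is finitely generated in each degree, since $T$ has a finite resolution by tensor products of symmetric powers. For $Z=\overline Y_n$, \eqref{eq-obs} says that $H^1(\overline C)=0$. So $H^1(C)=0$, and $H^0(C)\to H^0(\overline C)$ is onto. Thus our morphism $\overline Y_n\to\overline T[-n]$ lifts to $A$.

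By (a) we have obtained a morphism $Y_n\to T\{j\}[-n]$ in $\C$. It induces the projection of $E(Y_n)$ onto its part of degree $n$. We let $Y_{n+1}$ be its fibre.

(2) The cohomology of $Y_n$ lies in degrees $\ge n$, so the spectral sequence of the tower converges, and it has a single row. A finite tower with layers $T_r[-r]$ is a convolution of the complex $T_\bullet$. Such a convolution is unique up to isomorphism, because negative extension groups vanish.

(3) Put $Z=Y_{n'+1}[1]$. We must show that the connecting morphism $Y_{[n,n']}\to Z$ is zero. The cohomology of $Z$ and of all $\overline Z/F_j\overline Z$ lies in degrees $\ge n'$. By (b), $\Hom_\C(T_r\{j_r\}[-r],Z)$ vanishes for $r<n'$, and for $r=n'$ it injects into
$$\Hom(T_{n'},H^{n'}Z)\subset\Hom(T_{n'},T_{n'+1})\;.$$
Hence $\Hom_\C(Y_{[n,n']},Z)$ injects into the latter group. The connecting morphism is sent to the differential.
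\end{proof}

\subsection{The untwisted factors}
We write $E(K)=\bigotimes_\alpha E_\alpha$ as a tensor product of Hopf subalgebras, indexed by the following \emph{types} $\alpha$:
\begin{align*}
&E_0=\Lambda^*(Vx_{0,0})\;,\\
&E_i=S^*(Vy_{0,i-1})\otimes\Lambda^*(Vx_{0,i})&&(i\ge1)\;,\\
&E_{(s,m)}=\Lambda^*(Vx_{s,m})\otimes S^*(Vy_{s,m})&&(s\ge1,\ m\ge0)\;,
\end{align*}
and $E_-$, the algebra on all the generators with $s<0$. The types $0$, $i$ and $(s,m)$ correspond to the first three rows of the table defining $\M$.

\begin{proposition}\label{prop-split}
For each type $\alpha$ and each biweight $w$ there is a morphism $\phi^w_\alpha:Q^w_\alpha\to K^w$ in $\C$ such that $E(\phi_\alpha^w)$ is an isomorphism onto $E^w_\alpha$. One can take $\phi_0=\eta$. For $\alpha\ne-$, the underlying complex of $Q_\alpha$ is the localization of the corresponding factor of $\M$.
\end{proposition}
\begin{proof}
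\emph{Construction.} In biweight $(0,0)$ we take $Q_\alpha=A$. We proceed by induction on $a+b$, where $w=(a,b)$. Once the $\phi_\alpha$ are constructed up to a given biweight, their product
$$\Phi:\textstyle\bigotimes_\alpha Q_\alpha\to K$$
is an isomorphism up to that biweight, since $E(\Phi)$ is. The components of $\Phi^{-1}$ are morphisms $\psi_\alpha:K\to Q_\alpha$, which induce the projections $E(K)\to E_\alpha$.

Call \emph{mixed} a family $(w_\alpha)$ of biweights with sum $w$ and with $r\ge2$ nonzero members. For such a family, $\Delta_r$ and the $\psi_\alpha$ already constructed give a morphism $K^w\to\bigotimes_\alpha Q_\alpha^{w_\alpha}$. It induces the projection of $E(K^w)$ onto $\bigotimes_\alpha E_\alpha^{w_\alpha}$. Only finitely many families contribute to each cohomological degree. So these morphisms assemble into a morphism from $K^w$ to the direct sum of their targets, and its fibre $Y$ satisfies
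$$E(Y)=\textstyle\bigoplus_\alpha E^w_\alpha\subset E(K^w)\;.$$
If $a>b$, only the type $-$ contributes, and we put $Q^w_-=Y$. If $a\le b$, then $Y=0$ unless $w=(d,q^sd)$ with $s\ge0$. In that case $E(Y)$ consists of the following terms, for $0\le u\le d$.
\begin{itemize}
\item If $s=0$: the functor $\Lambda^d$ in degree $-d$, of type $0$, and for each $i\ge1$ the functors $S^{d-u}\otimes\Lambda^u$ in degrees $(2i-2)d+u$, of type $i$.
\item If $s\ge1$: for each $m\ge0$ the functors $S^{d-u}\otimes\Lambda^u$ in degrees $2q^smd-u$, of type $(s,m)$.
\end{itemize}
Each type occupies an interval of degrees, in which $u$ varies by steps of one. Two different intervals are at distance at least $d$. So lemma \ref{lm-rigid} applies to $Y$.

We claim that the differential of $T_\bullet$ leaving the last term of each interval is zero. Its target is zero unless $w=(1,1)$. In that case $Y=K^{1,1}$, and $T_n=I$ for all $n\ge-1$. By \eqref{eq-THH}, the cohomology of $T_\bullet$ is free of rank one in degree $-1$ and vanishes in even degrees. Hence its differentials are alternately zero and nonzero. Up to units they are
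\begin{equation}\label{eq-one}
I\xrightarrow{\,0\,}I\xrightarrow{\,h_1\,}I\xrightarrow{\,0\,}I\xrightarrow{\,h_2\,}I\to\cdots,\qquad h_iA=i\dd A\;.
\end{equation}
This proves the claim.

If $[n,n']$ is the interval of type $\alpha$, we put $Q^w_\alpha=Y_{[n,n']}$. We let $\phi_\alpha^w$ be the section given by lemma \ref{lm-rigid}(3), followed by $Y_n\to Y\to K^w$. For degree reasons it has the required effect on $E$. For $\alpha=0$ we use $\eta$ instead, which has the same property because it is multiplicative. This completes the induction.

\emph{Identification.} Let $\alpha$ be $i$ or $(s,m)$, and write $Q^d_\alpha$ for the component of weight $d$. For $d=1$ it is a complex $I\xrightarrow{h}I$. If $\alpha=i$, then $h=h_i$ by \eqref{eq-one}. If $\alpha=(s,m)$, lemma \ref{lm-rho}(4) with $\lambda=t$ shows that $t$ kills its cohomology. Moreover $\overline Q^1_\alpha\neq0$, because the class $x_{s,m}$ has lower filtration and lower degree than $y_{s,m}$, so that they cannot cancel. Thus $h=t$ up to a unit.

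For general $d$, the terms of $Q^d_\alpha$ are those of the de Rham complex if $\alpha=i$, and those of the Koszul complex if $\alpha=(s,m)$. The morphisms between two consecutive terms form a free $A$-module, of rank one by the Pieri rule. The standard differential $\partial_e$ ($0\le e<d$) generates this module, since it is nonzero modulo $\p$. So $Q_\alpha^d$ has differentials $c_e\partial_e$ with $c_e\in A$.

Consider the multilinear part $X_{\mathrm{ml}}$ of a complex $X$, that is, the weight space $(1,\dots,1)$ of $X(A^d)$. The multilinear part of the standard complex is the $d$-th tensor power of $A\xrightarrow{1}A$, which is split exact. So $(Q_\alpha^d)_{\mathrm{ml}}$ is the direct sum over $e$ of $\binom{d-1}{e}$ copies of $A\xrightarrow{c_e}A$, placed in positions $e$ and $e+1$. On the other hand, the product of $K$ and the maps $\phi_\alpha$, $\psi_\alpha$ give a morphism
$$Q^1_\alpha(A)^{\otimes d}\to(Q_\alpha^d)_{\mathrm{ml}}\;.$$
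It is an isomorphism on $E$, hence an isomorphism. Its source is the same direct sum with all the $c_e$ replaced by $h\ne0$. Comparing cohomology, we find that $c_eA=hA$ for all $e$. After rescaling the terms by units, the differential of $Q^d_\alpha$ is therefore $h$ times the standard one. This is the localization of $\Omega^d(i\dd)$, respectively of $L^d_{\p,0}$, with the stated shift.
\end{proof}

\subsection{The twisted factors}
The last term of $Q^d_i$, for $i\ge0$, gives a morphism $\Lambda^d\{0\}[-(2i-1)d]\to K^{d,d}$ in $\C$. By adjunction it is a morphism in the derived category of ordinary functors
$$g^d_i:\Lambda^d[d][-2id]\to\Lambda^d[d]\;.$$
Its reduction factors through $F_0\overline K$, and maps $\Lambda^d$ isomorphically onto $\Lambda^d(Vx_{0,i})$. Now $\Lambda^d$ has only scalar automorphisms. Moreover a morphism out of the projective functor $\otimes^d$ is determined by its effect on cohomology. Denoting the product by $\mu$, we deduce that
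\begin{equation}\label{eq-mult}
\overline g^{\,d}_i\circ\mu=c\;\mu\circ(\overline g^{\,1}_i)^{\otimes d}\quad\text{for some }c\in k^\times.
\end{equation}

Let $s\ge1$. The underlying ordinary functor of $I^{(s)}_\p$ is $I/\p I$. It has two resolutions of length one with projective values: the one which defines $L^d_{\p,s}$, and $I\xrightarrow{t}I$. Their fibre product is a third one, which maps onto both. On each value the kernels are split and contractible, so these maps induce quasi-isomorphisms of Koszul algebras. Thus, as an algebra in ordinary functors, $L^*_{\p,s}$ is quasi-isomorphic to the Koszul algebra $\Lambda^*\otimes S^*$ of $I\xrightarrow{t}I$. Two consequences follow.
\begin{itemize}
\item The algebra $H^*(\overline L^*_{\p,s}(V))$ is the tensor product of the exterior algebra on $H^{-1}(\overline L^1_{\p,s}(V))$ and the symmetric algebra on $H^0(\overline L^1_{\p,s}(V))$.
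\item The projection onto $\Lambda^*$ gives multiplicative morphisms $f^d:L^d_{\p,s}\to\Lambda^d[d]$. The morphism $f^1:I/\p I\to I[1]$ is the Bockstein.
\end{itemize}
For $m\ge0$ and $i=q^sm$, let
$$\theta^d_{s,m}:L^d_{\p,s}[-2id]\to K^{q^sd,d}$$
be the morphism of complexes of strict polynomial functors adjoint to $g_i^d\circ f^d$.

\begin{lemma}\label{lm-twist}
The reduction of $\theta^1_{s,m}$ maps the two cohomology functors of its source isomorphically onto $V_{-s}\,x_{-s,m}$ and $V_{-s}\,y_{-s,m}$. The reduction of $\theta^d_{s,m}$ sends a product of $d$ classes to a nonzero multiple of the product of their images by $\theta^1_{s,m}$.
\end{lemma}
\begin{proof}
The second assertion follows from \eqref{eq-mult} and the multiplicativity of the $f^d$.

In biweight $(q^s,1)$, $E(K)$ has one copy of $V_{-s}$ in each of the degrees $2q^sm-1$ and $2q^sm$, with filtrations $0$ and $1$. The connecting map lowers the filtration and raises the degree by one, so it is zero. Hence this is also the cohomology of $\overline K^{q^s,1}$. By lemma \ref{lm-rho}(4), $t$ kills $H^*(K^{q^s,1})$. It follows that $H^n(K^{q^s,1})$ is $I^{(s)}_\p$ for $n=2q^sm$, and is zero in the other degrees.

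The functor $I_\p^{(s)}$ is simple. So it suffices to show that $\theta^1_{s,m}$ is nonzero on $H^{2i}$, that is, that the composite
$$\Gamma^{q^s}\to I/\p I\xrightarrow{f^1}I[1]\xrightarrow{g^1_i}I[2i+1]$$
is nonzero. Up to sign, it is the Bockstein of the composite of $\Gamma^{q^s}\to I/\p I$ with $\overline g^{\,1}_i$. The class $\overline g^{\,1}_i$ comes from a generator of $\Ext^{2i}_{\F_k}(I,I)$. By the last assertion of theorem \ref{thm-FLS}, the latter composite is a nonzero multiple of $x_{-s,m}$. Its Bockstein is nonzero because $H^{2i-1}(K^{q^s,1})=0$.
\end{proof}

\subsection{Proof of theorem \ref{thm-K}}\label{subsec-end}
Let $Q=\bigotimes_{\alpha\ne-}Q_\alpha$, and let $L$ be the tensor product of the factors in the last row of the table, for our prime $\p$. The factors attached to the other primes become trivial after localization. So $\M\otimes A\simeq Q\otimes L$ by proposition \ref{prop-split}. The product of the $\phi_\alpha$ and of the $\theta_{s,m}$ is a morphism
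$$\Phi_\p:Q\otimes L\to K\otimes A\;.$$
To show that it is an isomorphism, we reduce modulo $\p$ and evaluate on a vector space $V$. The complex $\overline L(V)$ is then a direct sum of shifted copies of $k$, indexed by the monomials $z$ of $E_-(V)$. By lemma \ref{lm-twist}, the image of such a summand in $H^*(\overline K(V))$ lifts to the step of the filtration given by $z$, and its class in $E(K)$ is a nonzero multiple of $z$. We place the summand in that filtration. Then $\overline\Phi_\p(V)$ lifts to a filtered map. Up to nonzero scalars, it induces on graded objects the product
$$\big(\textstyle\bigotimes_{\alpha\neq-}E_\alpha\big)(V)\otimes E_-(V)\to E(K)(V)\;,$$
which is bijective. So $\Phi_\p$ is an isomorphism, by Nakayama's lemma.

We now return to $R$. Write $\M^{a,b}=\M_0\oplus\M'$, where $\M_0$ is $\Lambda^a[a]$ if $a=b$ and zero otherwise. For $d\ge1$ the complexes $\Omega^d(\mathfrak a)$ and $L^d_{\p,s}$ are rationally acyclic. Hence $\M'$ has torsion cohomology, and it is the direct sum of its localizations $\M'_\p$.

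Choose a generator $t'$ of a positive power of $\p$. It acts invertibly on the cone of $K^{a,b}\to K^{a,b}\otimes R_\p$, whereas $\M'_\p[1/t']=0$. So the restriction of $\Phi_\p$ to $\M'_\p$ lifts to $K^{a,b}$. These lifts and $\eta$ define a morphism $\M^{a,b}\to K^{a,b}$ whose localization at each $\p$ is $\Phi_\p$. It is therefore an isomorphism. \qed

\begin{remark}
We do not claim that the isomorphism of theorem \ref{thm-main} is natural in $G$. A general strict polynomial functor $G$ with values in $\V_R$ has a resolution by finite sums of tensor products of symmetric powers. For such a $G$ we obtain only a spectral sequence, whose first page is given by the theorem.
\end{remark}

\section{Applications to the integral torsion in cohomology}\label{sec-4}

\subsection{The classical functors}
Put $X_0=Y_2=\Gamma$, $X_1=Y_1=\Lambda$ and $X_2=Y_0=S$. Theorem \ref{thm-main} and \eqref{eq-yoneda} give the nine classical pairs at once.

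\begin{corollary}\label{cor-nine}
For $0\le u,v\le2$ we have
$$\Ext^n_{\F_R}(X_u^a,Y_v^b)\simeq H^{n-ua-vb}\big((\Sigma^{u+v-1}\M^{a,b})(R)\big)\;.$$
\end{corollary}

Since $\Sigma$ commutes with tensor products, the right-hand side can be computed factor by factor.

\begin{proof}[Proof of theorem \ref{thm-explicit}]
Take $u=0$ and $v=1$, and recall that $\Lambda^j(R)=0$ for $j\ge2$. For $d\ge1$, the complex $\Omega^d(\mathfrak a)(R)$ is multiplication by $d$ from $\mathfrak a^d$ to $\mathfrak a^{d-1}$. Its cohomology is $R/d\mathfrak a$ in degree $1$. The complex $L^d_{\p,s}(R)$ is the inclusion $\p\to R$, with cohomology $R/\p$ in degree $0$. It remains to add the shifts in the table, and $b$.
\end{proof}

\begin{example}
The graded group $\Ext^*_{\F_\Z}(\Gamma^2,\Lambda^2)$ is the direct sum of the groups $\Z/i$ in degree $2i$ and $\Z/2i$ in degree $4i-1$, for $i\ge1$, and of the groups $\Z/\gcd(i,j)$ in degrees $2i+2j-1$ and $2i+2j$, for $1\le i<j$. The first nonzero group is $\Ext^3=\Z/2$.
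\end{example}

The bounds of \cite{Tou} may grow exponentially with the degree of the functors. For the pair $(\Gamma,\Lambda)$ there is a bound which does not depend on the functors at all.

\begin{corollary}
If $\Ext^n_{\F_\Z}(\Gamma^a,\Lambda^b)$ has an element of order $p^r$ with $r\ge2$, then $p^r\le n$. For all $d,i\ge1$, the group $\Ext^{(2i-1)d+1}_{\F_\Z}(\Gamma^d,\Lambda^d)$ has a direct summand $\Z/di$.
\end{corollary}
\begin{proof}
In theorem \ref{thm-explicit}, replace each torsion module by its free resolution of length one. All the complexes then lie in nonnegative degrees. The cohomology of a tensor product is killed by the order of any of its torsion factors. So an element of order $p^r$, $r\ge2$, requires a factor $\Z/di$ with $p^r\mid di$, and then $n\ge(2i-1)d\ge di$. The second assertion is read off from the theorem.
\end{proof}

\subsection{Mac Lane cohomology}
For a functor $G$ with values in $\V_R$, put $G^\sharp(U)=G(U^\vee)^\vee$. If $F$ also has values in $\V_R$, then $\Ext^*_{\F_R}(F,G)\simeq\Ext^*_{\F_R}(G^\sharp,F^\sharp)$. Indeed, both are the cohomology of the category $\V_R$ with coefficients in the bifunctor $\Hom_R(F,G)$. Theorem \ref{thm-main} thus computes Mac Lane cohomology with arbitrary strict polynomial coefficients.

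\begin{corollary}
Let $G\in\PP_{a,R}$ have values in $\V_R$, with $a\ge2$. Then
$$\Ext^n_{\F_R}(I,G)\simeq\bigoplus_{(\p,s)}\ \bigoplus_{m\ge0}\Ext^{n-1-2am}_{\PP_{a,R}}(G^\sharp,I^{(s)}_\p)\;,$$
where the first sum runs over the pairs such that $|R/\p|^s=a$.
\end{corollary}
\begin{proof}
The complex $\M^{a,1}$ is the sum of the $L^1_{\p,s}[-2am]\simeq I^{(s)}_\p[-2am]$ over these indices.
\end{proof}

For $R=\Z$, this sharpens the fact that these groups are $\mathbb{F}_p$-vector spaces when $a$ is a power of $p$ and vanish otherwise \cite{FP,Tou}.

\subsection{Cohomology of general linear groups}
Let $F$ and $G$ be strict polynomial functors with values in $\V_R$. We use Scorichenko's theorem, in the form proved in \cite{Dja}, see also \cite{DV}. It identifies the homology of $GL_\infty(R)$ with coefficients in the bifunctor $G^\vee\otimes F$ with
$$\textstyle\bigoplus_{u,v}H_u\big(GL_\infty(R);\mathrm{Tor}_v^{\F_R}(G^\vee,F)\big)\;,$$
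where the group acts trivially on the $\mathrm{Tor}$ modules. The $R$-linear dual of the complex computing these modules is $\RHom_{\F_R}(F,G)$. Together with twisted homological stability \cite{vdK}, theorem \ref{thm-main} gives the following.

\begin{corollary}
Let $F\in\PP_{a,R}$ have values in $\V_R$, and let $G$ be a tensor product of symmetric, exterior and divided powers. If $n$ is large with respect to $j$, $F$ and $G$, then
$$H^j\big(GL_n(R);\Hom_R(F(R^n),G(R^n))\big)\simeq\bigoplus_{u+v=j}H^u\big(GL_\infty(R);\Ext^v_{\PP_{a,R}}(F,\M^a(G))\big)\;.$$
\end{corollary}

\appendix
\section{Resolutions of finite type}

The following lemma is known, see \cite{DT3} for more general statements. We include the short proof in our setting.

\begin{lemma}\label{lm-fp}
A polynomial functor $F\in\F_R$ with finitely generated values has a resolution by finitely generated projective objects of $\F_R$.
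\end{lemma}
\begin{proof}
Say that a complex is \emph{of finite type} if it is quasi-isomorphic to a bounded above complex of finitely generated projectives. This property is stable under cones and tensor products. It passes from the terms, or from the cohomology functors, of a bounded above complex to the complex itself. We argue by induction on the degree $d$ of $F$. The case $d=0$ is clear.

By a theorem of Deligne \cite[Lecture IV]{Sch}, abelian groups $U$ have a functorial resolution by finite sums of groups $\Z[U^r]$. So $U\mapsto R\otimes_\Z U$ is of finite type, and so is its $d$-th tensor power. The $d$-th cross effect of $F$ is additive in each variable. It therefore corresponds to a finitely generated module over the noetherian ring $R\otimes_\Z\dots\otimes_\Z R$, with $d+1$ factors. Resolving this module by free modules of finite rank, we see that the diagonal $D$ of the cross effect is of finite type.

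By the bar construction, the homotopy orbits $D_{h\Si_d}$ are of finite type too. The canonical map $D_{h\Si_d}\to F$ is a quasi-isomorphism on $d$-th cross effects. So the cohomology functors of its cone have degree less than $d$, and they have finitely generated values. By induction the cone is of finite type, hence so is $F$.
\end{proof}

\end{document}
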